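\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Ascr}{\mathcal{A}}
\newcommand{\Lscr}{\mathcal{L}}
\newcommand{\Mscr}{\mathcal{M}}
\newcommand{\Cscr}{\mathcal{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\mult}{mult}
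\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Supp}{Supp}

\title{Alterations of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
\noindent
We bound the failure of de Jong's alterations to be birational. Every $d$-dimensional variety over
an algebraically closed field of characteristic $p>0$ has a smooth separable alteration whose degree
is a power of $p$ and is at most a constant $N(d)$, which depends neither on the variety nor on $p$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the distance between alterations and resolution of singularities in positive
characteristic. Let $X$ be a projective variety over an algebraically closed field $k$ of
characteristic $p>0$. The resolution problem asks for a birational morphism $X'\rightarrow X$ from a
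smooth projective variety. In arbitrary dimension one has the following substitutes:
\begin{itemize}
\item a generically finite surjection $X'\rightarrow X$, or alteration, by de Jong~\cite{dejong};
\item an alteration of degree prime to a given prime $\ell\neq p$, by Gabber~\cite{ilo};
\item an alteration whose degree is a power of $p$, by Temkin~\cite{temkin}.
\end{itemize}
The last two theorems control the primes which divide the degree, but not its size. Each proof
fibers $X$ in curves and extends the base until the generic fiber has stable reduction. The genus of
that fiber, and with it the degree of the extension, grows with $X$.

We prove that the degree can be bounded in terms of the dimension alone.

\begin{theorem}\label{thm:main}
For each $d\geq 1$ there is an integer $N(d)$ with the following property. Let $k$ be an
algebraically closed field of characteristic $p>0$, let $X$ be a projective variety of dimension $d$
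over $k$, and let $Z\subsetneq X$ be a closed subset. Then there are a smooth projective variety $X'$
and a surjective, generically \'etale morphism $\varphi\colon X'\rightarrow X$ such that
\begin{enumerate}
\item[{\em (1)}] $\varphi^{-1}(Z)$ is a simple normal crossings divisor, and
\item[{\em (2)}] the degree of $\varphi$ is a power of $p$ and is at most $N(d)$.
\end{enumerate}
\end{theorem}

Thus, in each dimension, a single integer bounds the degree needed for all varieties in all
characteristics. When $p>N(d)$, condition (2) forces $\varphi$ to be birational. For small $p$ we do
not obtain a resolution, and for no $p$ do we claim that $\varphi$ is \'etale over the whole smooth
locus. The constant is effective but very large.

The proof has two parts. First, we show that $X$ is birational to a family of curves whose
\emph{local} wild monodromy groups have order bounded in terms of $d$, although the genus and the
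global monodromy group are unbounded. For this we choose a birational model which minimizes a
numerical complexity, and we deduce bounds on its multiplicities and polar multiplicities. Second, we
show that wild inertia groups of bounded order can all be removed by a cover of bounded $p$-power
degree. What remains is tame, and a theorem of Gabber handles it at no cost in degree.

\paragraph{Related work.}
Resolution of singularities is due to Hironaka~\cite{hironaka} in characteristic $0$. For threefolds
it is due to Abhyankar~\cite{abhyankar} when $p>5$ and to Cossart--Piltant~\cite{cp} in general, so
Theorem~\ref{thm:main} is of interest for $d\geq 4$. Bierstone, Grigoriev, Milman, and
W{\l}odarczyk~\cite{bgmw} show that Hironaka's algorithm works when $p$ exceeds a bound depending on
the equations of $X$. Proofs of resolution in all characteristics have been announced; see for
example~\cite{hu,tian}. We are not aware that they have been verified, and we do not use them.

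Section~\ref{sec:albanese} builds on Albanese's method of projecting from singular
points~\cite{albanese}, which gives a model with multiplicities at most $d!$. Abhyankar used that
bound to avoid wild ramification on threefolds; see~\cite{abhyankar,cutkosky}. We add the canonical
class and a boundary to the quantity being minimized. Section~\ref{sec:distillation} is a
quantitative form of Temkin's tame distillation theorem~\cite{temkin}, with a different proof. The
final assembly follows de Jong, Abramovich--de Jong~\cite{adj}, Gabber, and Temkin.

\paragraph{Outline.}
Section~\ref{sec:albanese} constructs the birational model and Section~\ref{sec:fibrations} fibers it
in curves. We bound the wild monodromy of the fibration in Section~\ref{sec:monodromy} and remove it
in Section~\ref{sec:distillation}. Theorem~\ref{thm:main} and some consequences are proved in
Section~\ref{sec:alterations}.

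\paragraph{Notation.}
The field $k$ is algebraically closed of characteristic $p>0$, and varieties are integral. A model of
a function field $K/k$ is a normal projective variety with function field $K$. In
Sections~\ref{sec:albanese} and~\ref{sec:fibrations}, points are closed unless we say otherwise.
Given a subvariety $Z\subseteq Y$ and an ideal $I\subseteq\Oscr_{Y,y}$ such that $\Oscr_{Z,y}/I$ has
finite length, $e_y(I;Z)$ is the Samuel multiplicity of $I$ on $\Oscr_{Z,y}$, taken to be $0$ if
$y\notin Z$. We extend this linearly to cycles and put $\mult_yZ=e_y(\fm_y;Z)$. For multiplicities and
reductions of ideals we refer to~\cite[Secs.~4.3,~7.1]{fulton} and~\cite[Chs.~8,~11]{hs}. We write
$\dd x=\dd x_1\wedge\cdots\wedge\dd x_d$ for a $d$-tuple $x$ of functions. The following constants
depend only on $d$:
$$c_0=(d+3)\,d!,\quad c_1=(d+1)c_0^2,\quad c_2=d(2d+1)^dc_1,\quad c_3=(d-1)c_2,\quad
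c_4=5^{c_3^2}\,c_3!.$$

\section{Albanese models}\label{sec:albanese}

Fix a function field $K/k$ of dimension $d\geq 2$ and a finite subset $\Phi\subseteq K^\times$. For a
model $Y$ of $K$, let $D_Y$ be the reduced sum of the prime divisors along which some element of
$\Phi$ has a zero or a pole. Let $\omega_Y=\Oscr_Y(K_Y)$ be the sheaf of rational $d$-forms which are
regular on the smooth locus. We construct a model on which $Y$, $D_Y$, and the ramification divisors
of general local coordinates have bounded multiplicity.

\begin{definition}[Complexity of a linear system]
A nonzero finite-dimensional $k$-subspace $W\subseteq K$ defines a rational map to $\bP(W)$. Let $X_W$
be the closure of its image. We call $W$ big if $\dim X_W=d$. In that case, let $Y_W$ be the
normalization of $X_W$ in $K$ and let $\Lscr$ be the pullback of $\Oscr(1)$ to $Y=Y_W$. The complexity
of $W$ is the integer
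$$\Psi(W)=(d+3)\Lscr^d+K_Y\cdot\Lscr^{d-1}+D_Y\cdot\Lscr^{d-1}.$$
By the projection formula, it may be computed on any model dominating $Y_W$.
\end{definition}

The next lemma is a standard use of Frobenius; compare Keeler~\cite{keeler} and
Schwede~\cite{schwede}.

\begin{lemma}\label{lem:frobenius}
Let $Y$ be a model, let $\pi\colon Y\rightarrow P$ be a finite morphism to a projective variety, and
let $\Ascr$ be very ample on $P$. The $\Oscr_P$-module $\pi_*\omega_Y\otimes\Ascr^{d+1}$ is generated by
its global sections away from the image of the singular locus of $Y$.
\end{lemma}

\begin{proof}
Let $\mathrm{Fr}$ be the absolute Frobenius of $Y$. For $e\gg 0$ and all $i>0$,
$$\rH^i(P,\pi_*\mathrm{Fr}^e_*\omega_Y\otimes\Ascr^{d+1-i})
=\rH^i(Y,\omega_Y\otimes\pi^*\Ascr^{p^e(d+1-i)})=0,$$
by Serre vanishing if $i\leq d$ and for dimension reasons if $i>d$. So
$\pi_*\mathrm{Fr}^e_*\omega_Y\otimes\Ascr^{d+1}$ is $0$-regular and hence globally generated. The
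iterated Cartier operator $\mathrm{Fr}^e_*\omega_Y\rightarrow\omega_Y$ is surjective on the smooth locus,
and the lemma follows.
\end{proof}

In particular, $\omega_Y\otimes\Lscr^{d+1}$ has a nonzero section on $Y_W$, so $\Psi(W)\geq 0$ for
every big $W$.

\begin{construction}[Projection from a point]\label{const:projection}
Let $W$ be big, put $Y=Y_W$, and let $x\in X_W$. Let $W'\subseteq W$ be the hyperplane of sections
vanishing at $x$ and fix $s_0\in W\smallsetminus W'$. The base ideal $I\subseteq\Oscr_Y$ of $W'$ cuts
out the finite fiber of $Y$ over $x$. Let $Y'$ be the normalized blow-up of $I$ and write
$I\Oscr_{Y'}=\Oscr(-E)$, where $E=\sum a_iE_i$. Let $v_i$ be the order of vanishing along the prime
divisor $E_i$, of functions or of $d$-forms.

There is a finite morphism $\pi'$ from $Y'$ to the blow-up $P'$ of $\bP(W)$ at $x$. The line bundle
$\Lscr'=\Lscr(-E)$ is generated by $W'$ and is ample on $E$. Put $b_i=E_i\cdot\Lscr'^{d-1}>0$.

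If $E_y$ is the part of $E$ over $y\in Y$, and $Z\subseteq Y$ is a subvariety of dimension $r\geq 1$
with strict transform $Z'$, then $e_y(I;Z)=-(-E_y)^r\cdot Z'$ by~\cite[Sec.~4.3]{fulton}. Write
$e_x(Z)=\sum_{y\mapsto x}e_y(I;Z)$. Since $\Lscr$ is trivial near $E$, we get
\begin{equation}\label{eq:drop}
Z\cdot\Lscr^r-Z'\cdot\Lscr'^r=e_x(Z)\qquad\text{and}\qquad e_x(Y)=\sum_ia_ib_i.
\end{equation}
Intersecting the divisor of $h\in K^\times$ on $Y'$ with $(-E_y)^{d-1}$ gives the formula of
Rees~\cite{rees},
\begin{equation}\label{eq:rees}
e_y(I;\divi_Yh)=\sum_{E_i\mapsto y}v_i(h)b_i.
\end{equation}

Now apply Lemma~\ref{lem:frobenius} to $\pi'$ and the very ample bundle of quadrics through $x$, which
pulls back to $\Lscr^2(-E)$. After trivializing $\Lscr$ by $s_0$, we obtain nonzero rational forms
$\omega_1,\ldots,\omega_n$ which are sections of $\omega_{Y'}(-(d+1)E)$ where $s_0\neq 0$. They generate
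$\pi'_*\omega_{Y'}(-(d+1)E)$ over $\Oscr_{P'}$ at the generic point of each $\pi'(E_i)$, because the
singular locus of $Y'$ has dimension at most $d-2$. Let $\omega_0$ be a general $k$-linear combination
of them. Then $v_i(\omega_0)=(d+1)a_i$ for all $i$, and $\divi_Y\omega_j$ is effective where $s_0\neq 0$
for all $j\geq 0$.
\end{construction}

\begin{lemma}\label{lem:drop}
If $W'$ is big, then $\Psi(W)-\Psi(W')\geq e_x(Y)+e_x(\divi_Y\omega_0)+e_x(D_Y)$.
\end{lemma}

\begin{proof}
The model $Y'$ dominates $Y_{W'}$, so we can compute $\Psi(W')$ on $Y'$. Represent both canonical
divisors by $\omega_0$. By~\eqref{eq:drop},
\begin{align*}
\Lscr^d-\Lscr'^d&=e_x(Y),\\
K_Y\cdot\Lscr^{d-1}-K_{Y'}\cdot\Lscr'^{d-1}&=e_x(\divi_Y\omega_0)-\textstyle\sum_i v_i(\omega_0)b_i
=e_x(\divi_Y\omega_0)-(d+1)e_x(Y),\\
D_Y\cdot\Lscr^{d-1}-D_{Y'}\cdot\Lscr'^{d-1}&\geq e_x(D_Y)-\textstyle\sum_i b_i\geq e_x(D_Y)-e_x(Y).
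\end{align*}
Multiply the first line by $d+3$ and add.
\end{proof}

The form $\omega_0$ need not come from $\Omega^d_{Y/k}$, and $Y\rightarrow X_W$ may be inseparable or
wildly ramified. The following lemma passes from $\omega_0$ to differentials of functions.

\begin{lemma}\label{lem:exact}
Suppose that $e_x(\divi_Y\omega_0)\leq c$ for an integer $c\geq 1$. Let $y\in Y$ lie over $x$ and let
$V\subseteq\fm_y$ be a finite-dimensional $k$-subspace generating $\fm_y$. For general $z\in V^d$, one
has $v_i(\dd z)\leq dca_i$ for every $E_i$ over $y$.
\end{lemma}

\begin{proof}
Let $Z$ be the part of $\divi_Y\omega_0$ whose components meet $\{s_0\neq 0\}$; it is effective. Choose
general $s_1,\ldots,s_d\in W'$. As sections of $\Lscr'$ they have no common zero on $E$, on the strict
transform of $Z$, or on $\{s_0=0\}$, since these have dimension $d-1$. Therefore
$\rho=(s_0:\cdots:s_d)\colon Y\rightarrow\bP^d$ is finite, the $s_j/s_0$ for $j\geq 1$ generate a
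reduction of $I$ at the points over $x$, and no other point of $Z$ maps to $o=(1:0:\cdots:0)$. The
projection formula for multiplicities gives $\mult_o\rho_*Z=e_x(Z)\leq c$.

Let $g$ be the pullback of a local equation of $\rho_*Z$ at $o$. The map
$(s_1:\cdots:s_d)\colon E_i\rightarrow\bP^{d-1}$ is finite and hence surjective, so $v_i$ restricts to
$a_i\ord_o$ on $k(\bP^d)$. Thus $v_i(g)\leq ca_i$. Also $\divi_Yg\geq Z$ near $y$. Putting
$u_j=\omega_j/\omega_0$, we conclude from normality that $gu_j\in\Oscr_{Y,y}$.

Fix $E_i$ over $y$, let $O$ be its local ring on $Y'$, and let $\xi$ be the generic point of
$\pi'(E_i)$. The $u_j$ generate $(\pi'_*\Oscr_{Y'})_\xi$ as an $\Oscr_{P',\xi}$-module, and $O$ is a
localization of that ring. In turn, $\Oscr_{P',\xi}$ is a localization of
$k[t_1,t_2/t_1,\ldots,t_m/t_1]$, where the $t_l$ are affine coordinates on $\bP(W)$ centered at $x$,
ordered so that $v_i(t_1)=a_i$. So the free rank $d$ module $\Omega^1_{O/k}$ is generated by $\dd t_1$,
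the $\dd(t_l/t_1)$, and the $\dd u_j$.

Let $M\subseteq\Omega^1_{O/k}$ be the $O$-span of $\dd V$. It contains $\dd h$ for every
$h\in\Oscr_{Y,y}$, and hence it contains
$$\dd t_1,\qquad t_1\,\dd(t_l/t_1)=\dd t_l-(t_l/t_1)\,\dd t_1,\qquad g\,\dd u_j=\dd(gu_j)-u_j\,\dd g.$$
It follows that $\fm_O^{ca_i}\Omega^1_{O/k}\subseteq M$. Taking $d$th exterior powers, some $z\in V^d$
satisfies $v_i(\dd z)\leq dca_i$. This condition on $z$ is open, and there are finitely many $i$.
\end{proof}

\begin{lemma}\label{lem:minimizer}
There is a big $W$ such that every hyperplane $W'\subseteq W$ is big and satisfies
$\Psi(W)-\Psi(W')\leq c_0$.
\end{lemma}

\begin{proof}
Let $H$ be a very ample divisor on a model $X$, and put $W_n=\rH^0(X,\Oscr(nH))\subseteq K$. Then
$$\dim W_n=n^dH^d/d!+O(n^{d-1})\qquad\text{and}\qquad\Psi(W_n)=(d+3)n^dH^d+O(n^{d-1}).$$

We first claim that a nonzero subspace $U\subseteq W_n$ which is not big has dimension at most
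$\dim W_n-\dim W_{n-1}=O(n^{d-1})$. Indeed, choose a general point of $X$ outside the base locus of $U$.
The fiber of $X\dashrightarrow X_U$ through it has positive dimension. Take a member
$\{\sigma=0\}$ of $|H|$ passing through the point and containing no component of that fiber. Counting
fiber dimensions, this divisor dominates $X_U$, even after removing the base locus. Since $X_U$ spans
$\bP(U)$, we get $U\cap\sigma W_{n-1}=0$, which proves the claim.

Among the big subspaces of $W_n$, let $W$ minimize $\Psi(W)-(c_0+\frac12)\dim W$. As $\Psi(W)\geq 0$,
$$(c_0+\tfrac12)\dim W\geq(c_0+\tfrac12)\dim W_n-\Psi(W_n)=\frac{n^dH^d}{2\,d!}+O(n^{d-1}).$$
For $n\gg 0$, the claim shows that every hyperplane $W'\subseteq W$ is big. By minimality, the integer
$\Psi(W)-\Psi(W')$ is at most $c_0+\frac12$.
\end{proof}

\begin{theorem}[Albanese models]\label{thm:albanese}
There is a model $Y$ of $K$ with the following property. Let $y\in Y$, let $V\subseteq\fm_y$ be a
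finite-dimensional subspace generating $\fm_y$, and let $z\in V^d$ be general. Then $z$ generates a
reduction of $\fm_y$, the form $\dd z$ is nonzero, and
$$\mult_yY\leq c_1\qquad\text{and}\qquad\mult_y(\divi_Y\dd z+D_Y)\leq c_1.$$
\end{theorem}

\begin{proof}
Take $Y=Y_W$ with $W$ as in Lemma~\ref{lem:minimizer}, and apply Construction~\ref{const:projection} to
the image $x$ of $y$. By Lemma~\ref{lem:drop}, the nonnegative integers $e_x(Y)$,
$e_x(\divi_Y\omega_0)$, and $e_x(D_Y)$ have sum at most $c_0$. Since $I\subseteq\fm_y$, we have
$\mult_yY\leq c_0$. A general $z$ generates a reduction of $\fm_y$, and Lemma~\ref{lem:exact} applies
with $c=c_0$; in particular $\dd z\neq 0$. The divisor of $\dd z$ is effective near $y$.
Using~\eqref{eq:rees} for $h=\dd z/\omega_0$, we find
$$\mult_y(\divi_Y\dd z+D_Y)\leq e_y(I;\divi_Y\omega_0+D_Y)+\sum_{E_i\mapsto y}v_i(h)b_i
\leq c_0+dc_0\sum_ia_ib_i\leq c_0+dc_0^2\leq c_1.\qedhere$$
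\end{proof}

\section{Fibrations in curves}\label{sec:fibrations}

Fix $Y$ as in Theorem~\ref{thm:albanese} and put $D=D_Y$. The theorem controls coordinates which are
general at a given point. A single fibration cannot be general at every point, so we need a bound
which fails only in codimension greater than $d$.

\begin{definition}[The local invariant]
For $y\in Y$ and $x\in\Oscr_{Y,y}^d$, let $(x')$ be the ideal generated by the $x_i-x_i(y)$ with $i<d$.
Set
$$\mu_y(x)=e_y((x');\divi\dd x+D)$$
if $\dd x\neq 0$ and, near $y$, the zero locus of $(x')$ meets the support of $\divi\dd x+D$ at most in
$y$. Otherwise, set $\mu_y(x)=\infty$.
\end{definition}

\begin{lemma}\label{lem:semicontinuity}
Let $T$ be a smooth variety and let $x$ be a $d$-tuple of regular functions on an open subset
$U\subseteq Y\times T$. The function $(y,t)\mapsto\mu_y(x(-,t))$ is upper semicontinuous on $U$.
\end{lemma}

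\begin{proof}
Let $\Mscr$ be the cokernel of the map $\Oscr_U\rightarrow\mathrm{pr}_Y^*\,\omega_Y(D)$ given by the
relative form $\dd x$, where $\omega_Y(D)=\Oscr_Y(K_Y+D)$. On a fiber over $T$ where $\dd x\neq 0$, the
sheaf $\Mscr$ has the same support and the same divisor as $\divi\dd x+D$. Let
$\psi\colon U\rightarrow B=\bA^{d-1}\times T$ be given by $x_1,\ldots,x_{d-1}$ and the projection. Our
function vanishes off $\Supp\Mscr$. It is finite at $u\in\Supp\Mscr$ exactly when
$\Supp\Mscr\rightarrow B$ is quasi-finite at $u$.

At such a point, $\Mscr$ is flat over $T$, being the cokernel of a fiberwise injective map of $T$-flat
sheaves. Multiplicities are Euler characteristics of Koszul complexes~\cite[Ch.~IV]{serre}, so the
value at $u$ is the Euler characteristic of $\Mscr_u\otimes^{\mathrm{L}}_{\Oscr_B}k(\psi(u))$. The
henselization $\Mscr_u^h$ is a finite module over the regular local ring $\Oscr^h_{B,\psi(u)}$, and this
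Euler characteristic is its rank.

Over some connected \'etale neighborhood $B'$ of $\psi(u)$, there is an open neighborhood of $u$ in
$\Supp\Mscr\times_BB'$ which is finite over $B'$ and in which $u$ is the only point of its fiber. Let
$\mathcal{N}$ be the direct image of $\Mscr$ on $B'$ from this neighborhood. The rank of $\mathcal{N}$ is the value
at $u$. For any other point $u'$ of the neighborhood, $\Mscr^h_{u'}$ is a direct summand of a
henselized stalk of $\mathcal{N}$, so the value at $u'$ is no larger.
\end{proof}

Embed $Y$ in a projective space. Put $r=2d+1$ and $\Ascr=\Oscr_Y(r)$, and let
$\Gamma\subseteq\rH^0(Y,\Ascr)$ be the image of the forms of degree $r$. Let $\Gamma_y\subseteq\Gamma$
consist of the sections vanishing at $y$.

\begin{lemma}\label{lem:cone}
Let $y\in Y$ and let $u$ be a linear form with $u(y)\neq 0$. Let $B_y\subseteq\Gamma_y^{d-1}$ be the set
of $(t_1,\ldots,t_{d-1})$ such that $\mu_y(t_1/u^r,\ldots,t_d/u^r)>c_2$ for every $t_d\in\Gamma$. Then
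$B_y$ is closed of codimension at least $d+1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:semicontinuity}, $B_y$ is a closed cone. So it suffices to find a linear subspace of
dimension $d+1$ which meets $B_y$ only in $0$.

Choose $z$ as in Theorem~\ref{thm:albanese}, with each $z_i$ a linear form divided by $u$, and put
$Z=\divi\dd z+D$. Let $J\subseteq\{1,\ldots,r\}$ consist of $d+1$ integers prime to $p$. For $j\in J$,
let $F_j=(F_{j,1},\ldots,F_{j,d})$ be a general tuple of homogeneous polynomials of degree $j$ in $z$.
Then
\begin{enumerate}
\item[(i)] $F_{j,1},\ldots,F_{j,d-1}$ generate a reduction of $(z)^j$ on each component of $Z$ through
$y$, and
\item[(ii)] $F_{j,1},\ldots,F_{j,d-1}$ and the Jacobian determinant $\Jac F_j$ have no common zero in
$\bP^{d-1}$.
\end{enumerate}
For (ii), note that the first $d-1$ polynomials meet transversally in $\bP^{d-1}$, at points where
$F_{j,d}\neq 0$. At such a point their differentials are independent and kill the Euler vector field,
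on which $\dd F_{j,d}$ takes the value $jF_{j,d}\neq 0$.

Let $x=\sum_{j\in J}\gamma_jF_j$ with $\gamma\in k^J$ nonzero, and let $j$ be least with $\gamma_j\neq 0$.
We have $\divi\dd x+D=Z+\divi(\Jac x)$, where the Jacobian is taken with respect to $z$. Property (i) is
unaffected by terms of higher degree, so $e_y((x');Z)=j^{d-1}\mult_yZ$. By (ii), the ideal
$(x',\Jac x)\subseteq k[[z]]$ has colength $j^{d-1}d(j-1)$. As $\widehat\Oscr_{Y,y}$ is finite of rank
$\mult_yY$ over $k[[z]]$, we obtain
$$\mu_y(x)=j^{d-1}\mult_yZ+j^{d-1}d(j-1)\mult_yY\leq dj^dc_1\leq c_2.$$
In particular $(x_1,\ldots,x_{d-1})\neq 0$. The tuples $(u^rx_1,\ldots,u^rx_{d-1})$, as $\gamma$ ranges over $k^J$,
form the required subspace.
\end{proof}

\begin{construction}[The fibration]\label{const:fibration}
Let $s=(s_0,\ldots,s_{d-1})\in\Gamma^d$ be general. By Bertini's theorem, its base scheme is a nonempty
finite reduced set of smooth points outside $D$. Blowing it up gives a morphism
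$f\colon\widehat Y\rightarrow\bP^{d-1}$. If $\lambda\in\bP^{d-1}$ and, say, $\lambda_0\neq 0$, then the
fiber $C_\lambda$ is the subscheme of $Y$ cut out by
$$t_i=s_i-(\lambda_i/\lambda_0)s_0,\qquad 1\leq i\leq d-1.$$
Call a point of $\widehat Y$ good if $f$ is smooth there and, in case the point lies on $D$, the map
$D\rightarrow\bP^{d-1}$ is \'etale there. Call it bad otherwise. All points of the exceptional divisors
are good.
\end{construction}

\begin{proposition}\label{prop:fibration}
For general $s$, the following hold.
\begin{enumerate}
\item[{\em (a)}] The generic fiber $C$ of $f$ is a smooth, geometrically connected curve over
$F=k(\bP^{d-1})$, and $D_F=D\cap C$ is \'etale over $F$.
\item[{\em (b)}] Each fiber $C_\lambda$ contains at most $d-1$ bad points.
\item[{\em (c)}] For each bad $y\in C_\lambda$, there are a local generator $\tau_y$ of $\Ascr$ and a
function $x_d\in\Oscr_{Y,y}$ such that $\mu_y(t_1/\tau_y,\ldots,t_{d-1}/\tau_y,x_d)\leq c_2$.
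\end{enumerate}
\end{proposition}

\begin{proof}
Stratify $Y$ by the union of the singular loci of $Y$ and $D$, the rest of $D$, and the complement.
These strata have dimensions at most $d-2$, $d-1$, and $d$. For $y$ in one of them and a fixed nonzero
value $s(y)$, being bad at $y$ is a condition on the first derivatives of $s$ of codimension $0$, $1$,
and $2$, respectively. So for general $s$ the bad locus has dimension at most $d-2$ and misses the
generic fiber. The exceptional divisors give rational points of the integral curve $C$, and (a) follows.

Since $r\geq 2d-1$, the $1$-jets of elements of $\Gamma$ at any $d$ distinct points are independent.
That $d$ points with nonzero values lie in a common fiber is a condition of codimension $(d-1)^2$ on
these values. As $d(d-2)-(d-1)^2<0$, a general $s$ has no $d$ bad points in one fiber. This is (b).

For (c), fix a linear form $u$. Consider the pairs $(y,s)$ with $u(y)\neq 0$ and $s_0(y)\neq 0$ for
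which the tuple $(s_i-(s_i/s_0)(y)\,s_0)_{i\geq 1}$ lies in $B_y$. They form a locally closed subset of
$Y\times\Gamma^d$ by Lemma~\ref{lem:semicontinuity}. For fixed $y$, giving $s$ is the same as giving
$s_0$, the ratios $(s_i/s_0)(y)$, and this tuple. By Lemma~\ref{lem:cone}, the subset has codimension
at least $d+1$, so it does not dominate $\Gamma^d$. Now let $u$ run through the coordinates and let
each $s_j$ play the role of $s_0$.
\end{proof}

By (b), each $C_\lambda$ is a curve which is smooth outside a finite set and meets $D$ in a finite set.

\begin{lemma}\label{lem:genus}
Let $g$ be the genus of $C$ and let $g_1,\ldots,g_m$ be the geometric genera of the irreducible
components of $C_\lambda$. Then $2g-2\sum g_j\leq c_3$. Moreover, $D\cap C_\lambda$ contains at least
$\deg D_F-c_3$ good points.
\end{lemma}

\begin{proof}
Write $(t)$ for the ideal of $C_\lambda$. We have $\deg D_F=D\cdot\Ascr^{d-1}=\sum_ye_y((t);D)$. A good
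point of $D\cap C_\lambda$ contributes $1$ and a bad point contributes at most $c_2$. This gives the
second statement.

The generic points of $C_\lambda$ are smooth points of $Y$. Choose a rational $d$-form $\omega$ and a
section $\tau\in\Gamma$ whose divisors contain no component of $C_\lambda$, and put
$Z=\divi\omega+(d-1)\divi\tau$. Let $\eta$ be the rational $1$-form on the normalization
$\widetilde C_\lambda$ of $(C_\lambda)_{\mathrm{red}}$ determined by the residue formula
$\omega=\dd(t_1/\tau)\wedge\cdots\wedge\dd(t_{d-1}/\tau)\wedge\eta$. Adjunction on a general fiber gives
$2g-2=Z\cdot\Ascr^{d-1}$. Hence
$$(2g-2)-\sum_j(2g_j-2)=\sum_{y\in C_\lambda}\delta_y,\qquad\text{where}\qquad
\delta_y=e_y((t);Z)-\sum_{P\mapsto y}\ord_P\eta$$
and $P$ runs over points of $\widetilde C_\lambda$.

If $y$ is bad, let $x=(t_1/\tau_y,\ldots,t_{d-1}/\tau_y,x_d)$ be as in
Proposition~\ref{prop:fibration}(c). If $y$ is good, choose a regular system of parameters $x$ of the
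same shape. Write $\omega=h\,(\tau_y/\tau)^{d-1}\dd x$. Near $y$ we then have $Z=\divi h+\divi\dd x$ and
$\eta=h\,\dd x_d$. The function $h$ is a unit at the generic points of the components of $C_\lambda$
through $y$, so it is a ratio of elements of $\Oscr_{Y,y}$ vanishing on none of these components. For a
nonunit $h_1$ of this kind, the associativity formula and the generic reducedness of $C_\lambda$ give
$$e_y((t);\divi h_1)=e_y((t,h_1);Y)=\sum_{P\mapsto y}\ord_Ph_1.$$
So the contributions of $h$ to $\delta_y$ cancel. As $\dd x_d$ is regular at the points $P$, we get
$\delta_y\leq e_y((t);\divi\dd x)$. This is $0$ if $y$ is good and at most $c_2$ if $y$ is bad. Thus
$2g-2\sum g_j\leq c_3+2-2m\leq c_3$.
\end{proof}

\section{Wild monodromy}\label{sec:monodromy}

We turn Lemma~\ref{lem:genus} into a bound on inertia groups. From now on, points need not be closed,
and composita are formed in a fixed separable closure.

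\begin{definition}[Inertia groups]
Let $S$ be a normal variety with function field $F$, let $L/F$ be a finite Galois extension, and let
$T$ be the normalization of $S$ in $L$. The inertia group at $t\in T$ consists of the elements of
$\Gal(L/F)$ which fix $t$ and act trivially on its residue field. We call these groups the inertia
groups of $L$ over $S$. The wild locus is the set of points of $S$ over which they have order divisible
by $p$, and $L$ is tame over $S$ if it is empty. If $S'\rightarrow S$ is a separable alteration with
$S'$ normal, the same terms over $S'$ refer to the extension $Lk(S')/k(S')$.
\end{definition}

The inertia groups over $s\in S$ are the Galois groups of $L$ over the fraction field of
$\Oscr_{S,s}^\sh$. The points whose inertia group contains a given element form a closed subset of $T$,
so the wild locus is a proper closed subset of $S$. Each inertia group over $S'$ is a subgroup of the
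inertia group at the image point of $T$.

\begin{proposition}[Bounded wild monodromy]\label{prop:monodromy}
In the situation of Proposition~\ref{prop:fibration}, choose $\ell\in\{3,5\}$ different from $p$. Let
$L/F$ be the Galois extension cut out by the action of $\Gal(\overline F/F)$ on
$\rH^1(C_{\overline F},\bF_\ell)$ and on $D_F(\overline F)$, where $\overline F$ is the separable closure.
Every $p$-subgroup of an inertia group of $L$ over $\bP^{d-1}$ has order at most $c_4$.
\end{proposition}

\begin{proof}
It is enough to treat an inertia group $I$ over a closed point $\lambda$. Let $f^\circ$ be the
restriction of $f$ to its smooth locus, whose fiber $C_\lambda^\circ$ is a dense open subset of
$\widetilde C_\lambda$. The sheaves $\mathrm{R}^if^\circ_!\bF_\ell$ give specialization maps
$$\rH^i_c(C_\lambda^\circ,\bF_\ell)\rightarrow\rH^i(C_{\overline F},\bF_\ell).$$
Their images are fixed by $I$, since they come from sections over $\Oscr^\sh_{\bP^{d-1},\lambda}$. They
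respect cup products and the trace $\mathrm{R}^2f^\circ_!\bF_\ell(1)\rightarrow\bF_\ell$, as these are
maps of sheaves compatible with base change. The resulting pairing on $\rH^1_c(C^\circ_\lambda,\bF_\ell)$
is pulled back from the perfect pairing on its quotient $\rH^1(\widetilde C_\lambda,\bF_\ell)$, so it has
rank $2\sum g_j$. The image in degree $1$ therefore has dimension at least $2\sum g_j$. By
Lemma~\ref{lem:genus}, $I$ acts trivially on a subspace of $\rH^1(C_{\overline F},\bF_\ell)$ of
codimension at most $c_3$.

Each good point of $D\cap C_\lambda$ extends to a section of $D$ over the strict henselization. So,
again by Lemma~\ref{lem:genus}, $I$ fixes all but at most $c_3$ elements of $D_F(\overline F)$.

A $p$-subgroup of $I$ acts semisimply on $\rH^1(C_{\overline F},\bF_\ell)$. By the definition of $L$, it
then embeds in the product of $\mathrm{GL}_{c_3}(\bF_\ell)$ and the symmetric group on $c_3$ letters.
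\end{proof}

\section{Bounded distillation}\label{sec:distillation}

In this section, $S$ is a normal projective variety of dimension $n\geq 1$ with function field $F$, and
$L/F$ is a finite Galois extension. We fix $q=p^a$ and assume that every $p$-subgroup of an inertia group
of $L$ over $S$ has order dividing $q$. The degree of $L/F$ is arbitrary. Let $m$ be the prime-to-$p$
part of $q!$. Our goal is to make $L$ tame by an alteration of $p$-power degree bounded in terms of $n$
and $q$.

\begin{lemma}\label{lem:pclosed}
There is a birational morphism $S_1\rightarrow S$ from a normal projective variety over which every
inertia group $I$ of $L$ has a normal Sylow $p$-subgroup $P$ with $I/P$ abelian.
\end{lemma}

\begin{proof}
Let $G=\Gal(L/F)$. The inertia group $I_V\subseteq G$ of a valuation ring $V$ of $L/k$ has the stated
form~\cite[Ch.~VI, \S12]{zs}, and so do its subgroups. For each $g\notin I_V$, choose $h_g\in V$ with
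$gh_g-h_g\notin\fm_V$. There is a $G$-equivariant model $T_V$ of $L$, mapping to $S$, on which all $h_g$
are regular at the center of $V$. The inertia group at that center is contained in $I_V$, and the same
holds on an open neighborhood. The Riemann--Zariski space of $L/k$ is quasi-compact, so it is covered by the
preimages of finitely many of these neighborhoods. Let $T$ be an equivariant model dominating the
corresponding $T_V$. Every point of $T$ is the center of a valuation, so we may take $S_1=T/G$.
\end{proof}

\begin{definition}[Condition $(\dagger)$]
We say that $S$ satisfies $(\dagger)$ if for every finite set $\Sigma\subseteq S$ there are
$f_1,\ldots,f_n\in F^\times$ with the following property. Over the normalization of $S$ in
$F(f_1^{1/m},\ldots,f_n^{1/m})$, each inertia group of $L$ at a point above $\Sigma$ is the direct product
of a $p$-group and a group of order prime to $p$.
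\end{definition}

A subgroup of such a product is again such a product. So $(\dagger)$ is inherited by the normalization
of $S$ in any finite separable extension of $F$.

\begin{lemma}\label{lem:kummer}
Assume Theorem~\ref{thm:main} in dimension $n$. There is a separable alteration $S_2\rightarrow S$ of
$p$-power degree at most $N(n)$ such that $S_2$ is smooth, projective, and satisfies $(\dagger)$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:main} to the variety $S_1$ of Lemma~\ref{lem:pclosed} and the branch locus of $L$.
Then blow up the strata of the resulting normal crossings divisor in order of increasing dimension. We
obtain a smooth $S_2$ over which $L$ is \'etale outside a divisor $E_1+\cdots+E_n$, where each $E_i$ is
smooth, though possibly empty or disconnected. Given $\Sigma$, let $f_i$ be a local equation of $E_i$ at
all points of $\Sigma$.

Let $F^\sh$ be the fraction field of the strict henselization of $S_2$ at a point of $\Sigma$, and let
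$I=\Gal(LF^\sh/F^\sh)$, with Sylow subgroup $P$. Let $I_0\subseteq I$ be the preimage of the subgroup of
$m$th powers in the abelian group $I/P$. The strict henselization is factorial and its units are $m$th
powers. So, by Kummer theory, the fixed field of $I_0$ lies in
$F^\sh(f_1^{1/m},\ldots,f_n^{1/m})$. The inertia groups which appear in $(\dagger)$ are therefore
subgroups of such groups $I_0$.

The image of $I/P$ in the outer automorphism group of $P$ has order prime to $p$ and dividing $q!$,
hence dividing $m$. So $I_0$ acts on $P$ by inner automorphisms. A Schur--Zassenhaus complement to $P$ in
$I_0$ has order prime to $p$ and must then act trivially. Thus $I_0$ is a direct product, as required.
\end{proof}

The next lemma is the heart of the section. Over a strict henselization, a wild inertia group can be
made smaller by an Artin--Schreier cover. Such a cover need not descend to $S$. We replace it by
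coherent cohomology classes and monic polynomials, whose existence can be checked after flat base change.

\begin{lemma}\label{lem:step}
Suppose that $q>1$ and that $S$ satisfies $(\dagger)$. Let $\Sigma$ be a finite subset of the wild locus.
There is a separable field extension $F'/F$, of $p$-power degree at most $q^{m^n}$, with the following
property. Let $S'$ be the normalization of $S$ in $F'$. If $s'\in S'$ lies over $s\in\Sigma$, then the
Sylow $p$-subgroups of the inertia groups over $s'$ are strictly smaller than those over $s$.
\end{lemma}

\begin{proof}
Choose $f_1,\ldots,f_n$ as in $(\dagger)$ and put $\widehat L=L(f_1^{1/m},\ldots,f_n^{1/m})$. As
$\widehat L/L$ has degree prime to $p$, replacing $L$ by $\widehat L$ does not change the orders of the
Sylow $p$-subgroups of inertia, over $S$ or over $S'$. Let $G=\Gal(\widehat L/F)$ and let $H\subseteq G$ be
the subgroup fixing the $f_i^{1/m}$. Then $A=G/H$ is abelian of order dividing $m^n$. Below, $\chi$ runs
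over the characters $A\rightarrow k^\times$.

Choose distinct prime divisors $w_0$ and $w_\chi$ on $S$, one for each $\chi$, which contain no point of
$\Sigma$ and along which $\widehat L$ is unramified. Let $O$ be the semilocal ring of $S$ at $\Sigma$ and
the generic points of these divisors, which define maximal ideals of $O$. Let $B$ be the integral closure
of $O$ in $\widehat L$.

\emph{Step 1: cocycles.} Let $t$ be a prime of $B$ over $s\in\Sigma$, and let $I_t\subseteq H$ be its
inertia group in $H$. Restriction and reduction give a $k$-linear map
$$r_t\colon\rH^1(H,B)\rightarrow\mathrm{Hom}(I_t,k(t)).$$
We claim that $r_t\neq 0$. Group cohomology commutes with the flat base change $O\rightarrow O_s^\sh$. The
ring $B\otimes_OO_s^\sh$ is a product of strictly henselian local rings, and the stabilizer in $H$ of a
factor $B_t^\sh$ is $I_t$. By Shapiro's lemma, $\rH^1(H,B)\otimes_OO_s^\sh$ surjects onto
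$\rH^1(I_t,B_t^\sh)$. By $(\dagger)$, the group $I_t$ has a nontrivial $p$-group as a direct factor, so there is a
nonzero homomorphism $I_t\rightarrow\bF_p\subseteq B_t^\sh$. It defines a class with nonzero reduction.
This proves the claim.

Since $|A|$ is prime to $p$, restriction identifies $\bigoplus_\chi\rH^1(G,B\otimes\chi^{-1})$ with
$\rH^1(H,B)$. For each $\chi$, choose a cocycle $\xi_\chi\colon G\rightarrow B\otimes\chi^{-1}$ whose class
is not killed by any of the maps $r_t$ which are nonzero on the $\chi$th summand. This is possible
because $k$ is infinite and there are finitely many $t$. Thus, for each $t$, there is a $\chi$ with
$r_t(\xi_\chi)\neq 0$. By the cocycle condition, the action of $G$ on $B$ extends to $B[T_\chi]$ via
$$g(T_\chi)=\chi(g)\,(T_\chi+\xi_\chi(g)).$$

\emph{Step 2: monic polynomials.} Let $M_\chi$ be the $O$-module of polynomials
$\Theta\in B[T_\chi]$ of degree at most $q$ such that $g\Theta=\chi(g)^q\Theta$ for all $g\in G$. The
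coefficient of $T_\chi^q$ defines a map $M_\chi\rightarrow B^G=O$, which we claim is surjective. This can
be checked after base change to the strict henselizations of $O$. There, $G$ permutes the local factors of
$B$ transitively. So it is enough to find, over one factor, a monic polynomial of degree $q$ which
transforms by $\chi^q$ under the stabilizer $I$ of that factor. Let $P$ be a Sylow $p$-subgroup of the
inertia group $I$. Then $|P|$ divides $q$ and $\chi$ is trivial on $P$, so we may take
$$\frac1{[I:P]}\sum_{g\in I/P}\chi(g)^{-q}\,g\Bigl(\prod_{h\in P}h(T_\chi)^{q/|P|}\Bigr).$$
Hence there is a monic $\Theta_\chi\in M_\chi$ of degree $q$.

\emph{Step 3: irreducibility and separability.} Let $w$ be one of the auxiliary divisors. As $B_w$ is
Galois and \'etale over $O_w$, descent gives a $G$-invariant element $T'=uT_\chi+b$ with
$u\in B_w^\times$ and $b\in B_w$. Multiplication by $u^q$ identifies $(M_\chi)_w$ with the polynomials of degree at most
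$q$ in $O_w[T']$, and it matches the monic elements of degree $q$. We are free to add to $\Theta_\chi$ any
element of $M_\chi$ of smaller degree. By the Chinese remainder theorem, we may therefore assume that
$\Theta_\chi$ corresponds to an Eisenstein polynomial at $w_\chi$ and to a polynomial with separable
reduction at each of the other auxiliary divisors.

Let $B'$ be the tensor product over $B$ of the algebras $B[T_\chi]/(\Theta_\chi)$. It is finite over $B$ and
carries an action of $G$. By Galois descent, $B'\otimes_OF=\widehat L\otimes_FF'$, where
$F'=\bigotimes_\chi F_\chi$ and each $F_\chi$ is an $F$-algebra of degree $q$. The condition at $w_0$ shows
that $F_\chi$ is separable. It is Eisenstein at $w_\chi$, where the other factors are unramified. So $F'$ is
a separable field extension of degree $q^{|A|}$.

\emph{Step 4: the new inertia groups.} The inertia groups of $\widehat L$ over the points of $S'$ above
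$\Sigma$ are inertia groups for the action of $G$ on the normalization of $B'$. Consider a prime of this
normalization lying over a prime $t$ of $B$ as in Step 1, and let $P'$ be a $p$-subgroup of its inertia
group. Then $P'\subseteq I_t$. For $g\in P'$, the element $\xi_\chi(g)=g(T_\chi)-T_\chi$ vanishes at that
prime, and hence at $t$. So $P'$ lies in the kernel of every $r_t(\xi_\chi)$. One of these is a nonzero
homomorphism to a group of exponent $p$, so its kernel has index divisible by $p$ in $I_t$. Thus $P'$ is
smaller than a Sylow $p$-subgroup of $I_t$.
\end{proof}

\begin{theorem}[Bounded distillation]\label{thm:distillation}
Assume Theorem~\ref{thm:main} in dimension $n$. There is a separable alteration $S'\rightarrow S$, with
$S'$ normal and projective, over which $L$ is tame and whose degree is a power of $p$ bounded by
$N(n)\,q^{anm^n}$.
\end{theorem}

\begin{proof}
If $q=1$, take $S'=S$. Otherwise, use Lemma~\ref{lem:kummer} to arrange $(\dagger)$. Let $\Sigma$ be the set
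of generic points of the wild locus. Apply Lemma~\ref{lem:step} to $\Sigma$, then to the points above
$\Sigma$ which are still wild, and so on. After at most $a$ steps, no point above $\Sigma$ is wild. The
covers used are finite, so the dimension of the wild locus has dropped. That dimension was at most $n-1$ to
begin with, so the wild locus is empty after at most $n$ such rounds.
\end{proof}

\section{Alterations}\label{sec:alterations}

It remains to assemble the pieces. A toroidal pair $(V,\partial)$ is a normal variety with a reduced
divisor which is \'etale locally a toric variety with its boundary; equivalently, it is a log regular pair
of finite type over $k$. We use the following known results, in which all varieties are projective.
\begin{enumerate}
\item[(T1)] Let $S$ be smooth and let $E\subseteq S$ be a simple normal crossings divisor. If $T\rightarrow S$
is a normal Galois cover which is \'etale outside $E$ and has inertia groups of order prime to $p$, then
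$T$ and the preimage of $E$ form a toroidal pair. This is Abhyankar's lemma; see~\cite[Thm.~7.6]{illusie}.
\item[(T2)] Let $(T,\partial)$ be toroidal and let $\Cscr\rightarrow T$ be a stable pointed curve which is
smooth outside $\partial$. Then $\Cscr$ is toroidal, with boundary the union of the marked sections and the
preimage of $\partial$~\cite[Exp.~VI, 1.9]{ilo}.
\item[(T3)] Let a finite group $G$ act on a toroidal pair $(V,\partial)$, freely on $V\smallsetminus\partial$
and with inertia groups of order prime to $p$. There is an equivariant projective birational morphism
$V'\rightarrow V$ such that $(V'/G,\partial'/G)$ is toroidal, where $\partial'$ is the preimage of $\partial$.
This is Gabber's modification theorem~\cite[Exp.~VIII, Thm.~1.1]{ilo} combined
with~\cite[Exp.~VI, Thm.~3.2]{ilo}.
\item[(T4)] Let $(V,\partial)$ be toroidal and let $h_0,\ldots,h_M$ be units on $V\smallsetminus\partial$. There
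is a projective birational morphism $V'\rightarrow V$ such that $V'$ is smooth, the preimage of $\partial$ has
simple normal crossings, and the $h_i$ generate an invertible fractional ideal on $V'$. One takes the log
blow-up of this ideal and then a log resolution; see~\cite{niziol} and~\cite[Exp.~VIII, \S3.4]{ilo}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalization shows that we can take $N(1)=1$. Let $d\geq 2$ and assume the theorem in dimension $d-1$.
After blowing up $X$, we may assume that $Z$ is the support of a Cartier divisor. Embed $X$ in $\bP^M$ so
that none of the coordinates $\zeta_0,\ldots,\zeta_M$ vanishes on $X$. Choose a homogeneous polynomial $h$
which vanishes on $Z$ but not on $X$, and put
$$K=k(X),\qquad\Phi=\{\zeta_1/\zeta_0,\ldots,\zeta_M/\zeta_0,\;h/\zeta_0^{\deg h}\}.$$

Apply Sections~\ref{sec:albanese},~\ref{sec:fibrations}, and~\ref{sec:monodromy} to $K$ and $\Phi$. We obtain
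a smooth, geometrically connected curve $C$ over $F=k(\bP^{d-1})$ with function field $K$, an \'etale divisor
$D_F\subseteq C$ outside which the elements of $\Phi$ are units, and a Galois extension $L/F$ with group $G$.
Since $\Phi$ contains a nonconstant function, $D\neq 0$, and so $\deg D_F=D\cdot\Ascr^{d-1}\geq 3$.

Over $L$, the points of $D_F$ and the $\ell$-torsion points of the Jacobian of $C$ are rational. The moduli
scheme of smooth pointed curves with level $\ell$ structure has a projective compactification which carries a
stable pointed curve extending the universal one~\cite[2.24]{dejong}. So there is a $G$-equivariant model $T$
of $L$, mapping to $\bP^{d-1}$, over which $(C_L,D_L)$ extends to a stable pointed curve
$\Cscr\rightarrow T$. The action of $G$ on $C_L$ extends to $\Cscr$ and permutes the sections, because $T$ is
normal and isomorphism schemes of stable pointed curves are finite. Put $S=T/G$. Choose a proper closed subset
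$E\subseteq S$ such that, over its complement, $T\rightarrow S$ is \'etale, $\Cscr\rightarrow T$ is smooth, and
the elements of $\Phi$ are units away from the sections.

Let $q$ be the largest power of $p$ which is at most $c_4$. By Proposition~\ref{prop:monodromy}, the standing
hypothesis of Section~\ref{sec:distillation} holds for $S$, $L$, and $q$. Theorem~\ref{thm:distillation} gives
an alteration $S'\rightarrow S$ over which $L$ is tame. Applying the inductive hypothesis to $S'$ and the
preimage of $E$, we get a smooth $S''\rightarrow S'$ on which the preimage of $E$ has simple normal crossings.
The function field $F''$ of $S''$ is separable over $F$, and its degree is a power of $p$ bounded by
$$N(d)=N(d-1)^2\cdot c_4^{(d-1)\,c_4\,(c_4!)^{d-1}}.$$

Let $T''$ be the normalization of $S''$ in $LF''$, let $G''=\Gal(LF''/F'')\subseteq G$, and let
$\Cscr''=\Cscr\times_TT''$. Let $\partial\subseteq\Cscr''$ be the union of the sections and the preimage of $E$.
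By (T1) and (T2), the pair $(\Cscr'',\partial)$ is toroidal. The group $G''$ acts on it freely outside
$\partial$, and with inertia groups of order prime to $p$, since the corresponding statements hold on $T''$. By
(T3), we obtain a projective toroidal pair $(V,\partial_V)$ with function field
$$(K\otimes_FLF'')^{G''}=K\otimes_FF''$$
such that the elements of $\Phi$ are units outside $\partial_V$.

Finally, apply (T4) to the functions $\zeta_i/\zeta_0$ for $0\leq i\leq M$. We get a smooth projective variety
$X'$ with a simple normal crossings divisor $\partial'$, on which these functions define a morphism
$\varphi\colon X'\rightarrow X\subseteq\bP^M$. It is separable of degree $[F'':F]$. Neither $\zeta_0$ nor $h$
vanishes at a point of $\varphi(X'\smallsetminus\partial')$. So the divisor $\varphi^{-1}(Z)$ is contained in
$\partial'$, and it has simple normal crossings.
\end{proof}

\begin{corollary}
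Let $X$ be any $d$-dimensional variety over $k$ and let $Z\subsetneq X$ be closed. There are a separable
alteration $\varphi\colon X'\rightarrow X$ of $p$-power degree at most $N(d)$ and an open immersion of $X'$ into
a smooth projective variety $\overline X'$ such that $\varphi^{-1}(Z)\cup(\overline X'\smallsetminus X')$ is a
simple normal crossings divisor.
\end{corollary}

\begin{proof}
By Chow's lemma, we may assume that $X$ is open in a projective variety $\overline X$. Apply
Theorem~\ref{thm:main} to $\overline X$ and $Z\cup(\overline X\smallsetminus X)$.
\end{proof}

Thom~\cite{thom} showed that integral homology classes of degree $d$ are represented by manifolds after
multiplication by an integer depending only on $d$. Here is the analogue for algebraic cycles.

\begin{corollary}
Let $q_d$ be the largest power of $p$ which is at most $N(d)$. For every $d$-cycle $\alpha$ on a proper
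$k$-scheme $X$, the cycle $q_d\alpha$ is an integral linear combination of cycles $\varphi_*[X']$, where $X'$ is
a smooth projective variety of dimension $d$ and $\varphi\colon X'\rightarrow X$ is a morphism.
\end{corollary}

\begin{proof}
Apply the previous corollary to each component of $\alpha$. The degrees which occur divide $q_d$.
\end{proof}

\small
\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{abhyankar}
Shreeram Abhyankar, \emph{Resolution of singularities of embedded algebraic surfaces}, Academic Press, 1966.

\bibitem{adj}
Dan Abramovich and A.~J. de~Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom.
\textbf{6} (1997), 789--801.

\bibitem{albanese}
Giacomo Albanese, \emph{Trasformazione birazionale di una superficie algebrica in un'altra priva di punti
multipli}, Rend. Circ. Mat. Palermo \textbf{48} (1924), 321--332.

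\bibitem{bgmw}
Edward Bierstone, Dima Grigoriev, Pierre Milman, and Jaros{\l}aw W{\l}odarczyk, \emph{Effective Hironaka
resolution and its complexity (with appendix on applications in positive characteristic)}, arXiv:1206.3090 (2012).

\bibitem{cp}
Vincent Cossart and Olivier Piltant, \emph{Resolution of singularities of threefolds in positive characteristic
I, II}, J. Algebra \textbf{320} (2008), 1051--1082, and \textbf{321} (2009), 1836--1976.

\bibitem{cutkosky}
Steven Dale Cutkosky, \emph{Resolution of singularities for 3-folds in positive characteristic}, Amer. J. Math.
\textbf{131} (2009), 59--127.

\bibitem{dejong}
A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{fulton}
William Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{hironaka}
Heisuke Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero
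I, II}, Ann. of Math. (2) \textbf{79} (1964), 109--326.

\bibitem{hu}
Yi Hu, \emph{Introduction to universal equations and characteristic-free resolution}, arXiv:2608.10272 (2026).

\bibitem{hs}
Craig Huneke and Irena Swanson, \emph{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture
Note Series, vol. 336, Cambridge University Press, 2006.

\bibitem{illusie}
Luc Illusie, \emph{An overview of the work of K. Fujiwara, K. Kato, and C. Nakayama on logarithmic \'etale
cohomology}, Ast\'erisque \textbf{279} (2002), 271--322.

\bibitem{ilo}
Luc Illusie, Yves Laszlo, and Fabrice Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la
cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem{keeler}
Dennis Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. \textbf{130} (2008), 1327--1336.

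\bibitem{niziol}
Wies{\l}awa Nizio{\l}, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom.
\textbf{15} (2006), 1--29.

\bibitem{rees}
David Rees, \emph{Degree functions in local rings}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 1--7.

\bibitem{schwede}
Karl Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine
Angew. Math. \textbf{696} (2014), 69--87.

\bibitem{serre}
Jean-Pierre Serre, \emph{Local algebra}, Springer, 2000.

\bibitem{temkin}
Michael Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. (2) \textbf{186}
(2017), 97--126.

\bibitem{thom}
Ren\'e Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv.
\textbf{28} (1954), 17--86.

\bibitem{tian}
Chenxiao Tian, \emph{Resolution of singularities in positive characteristic: Frobenius--Hasse towers and
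exceptional-history descent}, arXiv:2608.20066 (2026).

\bibitem{zs}
Oscar Zariski and Pierre Samuel, \emph{Commutative algebra, Vol. II}, Van Nostrand, 1960.

\end{thebibliography}

\end{document}
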